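\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\x}{\mathbf x}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Cohen--Macaulay representation type under deformation}
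\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the semicontinuity conjecture for Cohen--Macaulay representation type over the complex numbers. In every dimension, and for isolated as well as non-isolated singularities, finite, discrete and tame type pass from the special fibre of a deformation to its geometric generic fibre. The proof compares the endomorphism algebra of a module on the total space with that of its reduction modulo the deformation parameter. For a suitably chosen module, the endomorphisms which fail to lift produce parameters on the special fibre.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Maximal Cohen--Macaulay (MCM) modules attach a classification problem to every Cohen--Macaulay singularity. Let $k$ be an uncountable algebraically closed field of characteristic zero, for instance $k=\mathbb C$. By a \emph{singularity} we mean a complete Cohen--Macaulay local $k$-algebra $R$ with residue field $k$. It is \emph{finite} (resp.\ \emph{discrete}) if it has finitely (resp.\ at most countably) many indecomposable MCM modules. It is \emph{tame} if it has no two-parameter family of indecomposable MCM modules. With these conventions each class contains the preceding one, and a wild singularity is never tame; see Remark~\ref{rem:definitions}. Let $K$ be the algebraic closure of $k((s))$. We say that $R$ \emph{deforms to} $R'$ if there is a complete noetherian local ring $\cR$, flat over $k[[s]]$, such that $\cR/s\cR\cong R$ and $R'$ is the completion of $\cR\otimes_{k[[s]]}K$ at a maximal ideal. Thus $R'$ is a singularity over $K$.

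The behaviour of representation type in families is well understood in low dimension. For finite-dimensional algebras, it is shown in \cite{Gab75} that finite type is an open condition, and in \cite{Gei95} that an algebra with a tame degeneration is tame. For reduced curve singularities, the semicontinuity of the number of parameters is established in \cite{Kno87a,DG96}, and deformation arguments enter the classification of tame curves in \cite{DG93}. In higher dimension, the cases known to us in the literature depend on explicit lists. The finite hypersurface singularities are the simple ones by \cite{BGS87,Kno87b}. The finite surface singularities are the quotient singularities by \cite{Aus86b,Esn85}, and it is proved in \cite{EV85} that this class is closed under deformation. Log canonical surface singularities are tame by \cite{DGK03}, and the converse for normal Gorenstein surfaces is obtained in \cite{FR18}. Many non-isolated surface singularities of discrete and tame type are found in \cite{BD17}.

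All these results support the \emph{semicontinuity conjecture}, recorded by Burban and Drozd after \cite[Conjecture~12.7]{BD17}. It has three clauses: a finite singularity deforms only to finite ones, a discrete singularity only to discrete ones, and a tame singularity never to a wild one. We prove all three in this paper, without using any classification of singularities.

Our argument resembles the method of Wang \cite{Wan26} for contraction algebras. A compound Du Val singularity is the total space of a one-parameter deformation of a Du Val singularity. The quotient of its contraction algebra by the deformation parameter is a stable endomorphism algebra on the surface; see \cite{DW16}. Wang obtains the representation type by comparing the algebra with this central quotient, after moving to a convenient model by flops. We apply two analogous operations to an arbitrary total space $\cR$. For an MCM $\cR$-module $\cX$, the central quotient $\End(\cX)/s\End(\cX)$ embeds in $\End(\cX/s\cX)$, and we are free to replace $\cX$ by another module with the same generic fibre.

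One obstacle is that $\cX$ need not be rigid, so the embedding has a cokernel, of some dimension $j$. This cokernel turns out to be the source of the theorem. If $\cX$ is indecomposable and its reduction has $m$ indecomposable summands, then $j\ge m-1$. On the other hand, for an extremal choice of $\cX$, the reduction acquires $j$ parameters in addition to those of the generic fibre. A $p$-parameter family over $R'$ therefore yields indecomposable modules on the special fibre whose numbers of parameters $t_1,\dots,t_m$ satisfy
\begin{equation}\label{eq:intro}
(t_1-1)+\dots+(t_m-1)\ge p-1 .
\end{equation}
The three clauses of the conjecture correspond to $p=0,1,2$. The role of $j$ is analogous to that of the non-liftable vector fields in Wahl's formula for the dimension of a smoothing component, proved in \cite{GL85}.

Another obstacle is that an MCM $R'$-module need not extend to the total space, and that MCM modules over a non-isolated singularity need not have finite-dimensional deformation spaces. We avoid both problems by passing to syzygies of modules of finite length.

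Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $R$ be a singularity of any dimension, not necessarily isolated, reduced or Gorenstein, and suppose that $R$ deforms to $R'$.
\begin{enumerate}
\item \textbf{Finite type.} If $R$ is finite, then $R'$ is finite.
\item \textbf{Discrete type.} If $R$ is discrete, then $R'$ is discrete.
\item \textbf{Tame type.} If $R$ is tame, then $R'$ is tame. In particular, $R'$ is not wild.
\end{enumerate}
\end{theorem}

The statements about families hold for noncommutative orders as well; see Theorem~\ref{thm:orders}. In an algebraic family over $\mathbb C$, the conclusions hold for the very general fibre; see Corollary~\ref{cor:verygeneral}. We do not claim that the three conditions are Zariski open.

The paper is organised as follows. Section~\ref{sec:prelim} introduces lattices and their deformations. Section~\ref{sec:families} expresses the number of parameters in terms of derivations. Section~\ref{sec:models} proves the inequality \eqref{eq:intro}. Section~\ref{sec:types} treats the tame, finite and discrete cases in turn.

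\section{Preliminaries}\label{sec:prelim}
Varieties are irreducible, and $\x=(x_1,\dots,x_d)$ with $d\ge0$. For an algebraically closed field $\ell\supseteq k$, we write $P(\ell):=\bigcup_a\ell((s^{1/a}))$ for the Puiseux field. It is algebraically closed, and $K=P(k)$. Homomorphisms and derivations act on matrices and power series coefficientwise.

\subsection{Orders and lattices}
Let $C$ be a field of characteristic zero or the ring $k[[s]]$. An \emph{order} over $C$ is a $C[[\x]]$-algebra $\Lambda$, possibly noncommutative, which is free of finite rank as a module. For a commutative noetherian $C$-algebra $A$, put $\Lambda_A:=\Lambda\otimes_{C[[\x]]}A[[\x]]$. A \emph{lattice over $A$} is a $\Lambda_A$-module $X$ which is free of finite rank $r=\rk X$ over $A[[\x]]$. In a basis it is given by a \emph{structure map} $\rho\colon\Lambda\to M_r(A[[\x]])$. A $C$-algebra homomorphism $\varphi\colon A\to A'$ gives a lattice $\varphi^*X=X_{A'}$ with structure map $\varphi(\rho)$. Lattices over a complete local ring satisfy the Krull--Schmidt theorem, and $m(X)$ denotes the number of indecomposable summands of $X$, counted with multiplicity. The $n$-th \emph{truncation} of $X$ is $X_{[n]}:=X/(x_1^n,\dots,x_d^n)X$.

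A singularity $R$ with a system of parameters $\x$ is an order over $k$, and its lattices over $k$ are the MCM modules. A \emph{family} over an affine $k$-variety $B$ is a finitely generated $\Lambda_{k[B]}$-module which is projective over $k[B][[\x]]$. Equivalently, it is flat over $B$ and its fibres are lattices. It becomes a lattice over $k[B]$ after shrinking $B$. We call it a \emph{$p$-parameter family} if $\dim B=p$, all fibres are indecomposable, and each isomorphism class occurs at only finitely many points.

The modules $\End(X)$ and $\Ext^1(X,X)$ are $H^0$ and $H^1$ of the Hochschild complex of $\Lambda$ over $C[[\x]]$ with coefficients in $M_r(A[[\x]])$. This complex consists of finite free $A[[\x]]$-modules and commutes with base change.

\begin{lemma}\label{lem:basic}
Let $X$ and $X'$ be lattices over a field $F$.
\begin{enumerate}
\item Extension of the field preserves linear independence in $\Ext^1(X,X)$. If $F$ is algebraically closed, it also preserves indecomposability.
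\item If $X_{[n]}\cong X'_{[n]}$ for all $n$, then $X\cong X'$. If $X$ is indecomposable, then so is $X_{[n]}$ for $n\gg0$.
\item A cocycle which becomes a coboundary on every truncation is a coboundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the flatness of $F[[\x]]\to F'[[\x]]$, by reducing $\Ext^1(X,X)$ and $\End(X)$ modulo powers of $(\x)$. By the Artin--Rees lemma, for $n\gg0$ every homomorphism $X_{[n]}\to X'_{[n]}$ agrees modulo $(\x)$ with a homomorphism $X\to X'$; see \cite{Gur85}. Applying this to isomorphisms and to idempotents gives (2). Part (3) holds because the submodule of coboundaries is $(\x)$-adically closed.
\end{proof}

The next lemma replaces the isomorphism between the central quotient of a contraction algebra and its surface algebra. For a lattice $\cX$ over a discrete valuation ring, we write $\overline\cX$ for its reduction to the residue field, and put
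\[
e(\cX):=\dim\Ext^1(\overline\cX,\overline\cX).
\]

\begin{lemma}\label{lem:central}
Let $\cX$ be a lattice over a complete discrete valuation ring $V$ with uniformiser $\pi$ and fraction field $L$. Put $E:=\Ext^1(\cX,\cX)$ and $E[\pi]:=\{\xi\in E\mid\pi\xi=0\}$.
\begin{enumerate}
\item There is an exact sequence
\[
0\to\End(\cX)/\pi\End(\cX)\to\End(\overline\cX)\to E[\pi]\to0 .
\]
\item If $e(\cX)<\infty$, then $\dim_L\Ext^1(\cX_L,\cX_L)\le e(\cX)$. In case of equality, the map $E\to\Ext^1(\cX_L,\cX_L)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplication by $\pi$ on the Hochschild complex gives (1) and an injection $E/\pi E\to\Ext^1(\overline\cX,\overline\cX)$. Since $V$ is complete and $E$ is $\pi$-adically separated, $E$ is generated over $V$ by $e(\cX)$ elements. The map $V[[\x]]\to L[[\x]]$ is flat. Hence $\Ext^1(\cX_L,\cX_L)$ is the $(\x)$-adic completion of the finite-dimensional space $E\otimes_VL$, and so is a quotient of it. This gives the inequality. Equality forces $E$ to be free and the quotient map to be bijective.
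\end{proof}

\subsection{Kodaira--Spencer classes}
Let $X$ be a lattice over a field $F$, with structure map $\rho$. For $\theta\in\Der_C(F)$, the map $\theta(\rho)$ is a cocycle. Its class $\kappa_X(\theta)\in\Ext^1(X,X)$ is independent of the basis and is $F$-linear in $\theta$. The same definition applies to truncations. We say that $\theta_1,\dots,\theta_p$ are \emph{independent on} $X$ if their classes are linearly independent, and we write $t(X)$ for the rank of $\kappa_X$. The class of a direct sum is block diagonal. Hence it vanishes if and only if it vanishes on each summand, and
\begin{equation}\label{eq:subadd}
t(X\oplus X')\le t(X)+t(X').
\end{equation}
Let $\varphi\colon F\to F'$ be a $C$-algebra homomorphism of fields, $\theta'\in\Der_C(F')$ and $a_i\in F'$. The definition gives
\begin{equation}\label{eq:chain}
\theta'\circ\varphi=\sum_ia_i\,\varphi\circ\theta_i
\quad\Longrightarrow\quad
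\kappa_{\varphi^*X}(\theta')=\sum_ia_i\,\varphi^*\kappa_X(\theta_i).
\end{equation}

\subsection{Versal deformations}
Let $V=\ell[[\pi]]$ be a $C$-algebra, and let $X$ be a lattice over $\ell$ with structure map $\rho_0$. A \emph{test ring} is a complete noetherian local $V$-algebra $A$ with residue field $\ell$. A \emph{lift} over $A$ is a structure map reducing to $\rho_0$. Two lifts are \emph{equivalent} if they are conjugate under a matrix reducing to the identity over $\ell$.

\begin{proposition}\label{prop:hull}
Suppose that $e:=\dim\Ext^1(X,X)$ is finite. There are a test ring $H=V[[z_1,\dots,z_e]]/I$, with $I\subseteq(\pi)+(z)^2$, and a lift $\rho_H$ over $H$ with the following properties.
\begin{enumerate}
\item Modulo $(\pi)+(z)^2$ we have $\rho_H\equiv\rho_0+\sum_hz_h\xi_h$, where the cocycles $\xi_h$ represent a basis of $\Ext^1(X,X)$.
\item Let $A'\to A$ be a surjection of test rings and $\rho'$ a lift over $A'$. Every pair consisting of a local $V$-algebra map $f\colon H\to A$ and an equivalence between $f(\rho_H)$ and $\rho'_A$ lifts to such a pair for $A'$ and $\rho'$.
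\end{enumerate}
\end{proposition}
\begin{proof}
Lifts are compatible with fibre products of rings, and conjugating matrices lift along surjections. Thus the functor of equivalence classes of lifts satisfies (H1)--(H3) of \cite[Theorem~2.11]{Sch68}. We take $H$ to be its hull, which gives (1). For a small extension of artinian rings, smoothness of the hull provides some lift of $f$. Lift the conjugating matrix arbitrarily. The resulting error is a cocycle, and by (1) it can be removed by adjusting the images of the $z_h$ and the matrix. The general case of (2) follows by induction on $i$ from the surjections $A'/\fm^{i+1}\to A'/\fm^i\times_{A/\fm^iA}A/\fm^{i+1}A$, where $\fm$ is the maximal ideal of $A'$.
\end{proof}

\subsection{Deformations of singularities}
We regard $k$ as the $k[[s]]$-algebra $k[[s]]/(s)$.

\begin{lemma}\label{lem:order}
Suppose that $R$ deforms to $R'$. After replacing $s$ by a root of $s$, there is a commutative order $\Lambda$ over $k[[s]]$ such that $\Lambda_k\cong R$ and $R'$ is a direct factor of $\Lambda_K$. Moreover, $\dim\Sing R'\le\dim\Sing R$.
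\end{lemma}
\begin{proof}
The chosen maximal ideal contracts to a prime $\fP\subset\cR$ such that $\cR/\fP$ is finite over $k[[s]]$. After adjoining a root of $s$, we may assume $\cR/\fP=k[[s]]$. Then $\fP$ maps onto the maximal ideal of $R$. Lift a system of parameters of $R$ to elements $\x$ of $\fP$. The Cohen--Macaulay ring $\Lambda:=\cR$ is finite and free over $k[[s,\x]]$. The ring $\Lambda_K$ is the product of the completions of $\cR\otimes_{k[[s]]}K$ at the maximal ideals containing $\x$, and $R'$ is one of them.

Write $\cR=k[[s,y_1,\dots,y_n]]/(f_1,\dots,f_c)$ with $y_i\in\fP$. Let $J$ be the ideal of $(n-d)$-minors of $(\partial f_i/\partial y_h)$. By the Jacobian criterion, $J$ defines the singular loci of both $R$ and $R'$. If $R'$ is singular, then
\[
\dim R'/JR'=\dim(\cR/J)_\fP\le\dim\cR/J-1\le\dim R/JR .\qedhere
\]
\end{proof}

\subsection{Main strategy}
The proof of Theorem~\ref{thm:main} has three steps.
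\begin{itemize}
\item \textbf{Step 1: replace families by derivations.} A $p$-parameter family exists precisely when some indecomposable lattice $M$ over an algebraically closed extension field has $t(M)\ge p$.
\item \textbf{Step 2: choose an extremal model.} We extend such a lattice across the special fibre, up to syzygies and direct summands. We choose an extremal extension and use its versal deformation to convert the cokernel in Lemma~\ref{lem:central}(1) into parameters.
\item \textbf{Step 3: read off the representation type.} The tame case is then immediate. The finite case uses the first Brauer--Thrall theorem, and the discrete case requires a count along the singular locus.
\end{itemize}

\section{Families and derivations}\label{sec:families}
A \emph{$d$-th syzygy} of a module is the cokernel of $P_{d+1}\to P_d$ in a resolution by finitely generated projective modules. Let $N$ be a $\Lambda_A$-module which is killed by a power of $(\x)$ and is free of finite rank over $A$. The Koszul complex of the operators $x_i\otimes1-1\otimes x_i$ on $A[[\x]]\otimes_AN$ is a free resolution of $N$ over $A[[\x]]$. It has length $d$ and commutes with base change. Hence the $d$-th syzygies of $N$ are projective over $A[[\x]]$, and they remain $d$-th syzygies after any base change.

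\begin{lemma}\label{lem:syzygy}
Let $M$ be an indecomposable lattice over a field $F$, and let $\theta_1,\dots,\theta_p$ be independent on $M$. For $n\gg0$ there is an indecomposable lattice $Y$ over $F$ such that:
\begin{enumerate}
\item $M_{[n]}$ is a direct summand of $Y_{[n]}$, so that $\rk Y\ge\rk M$;
\item $\theta_1,\dots,\theta_p$ are independent on $Y$;
\item every $d$-th syzygy of $M_{[n]}$ has $Y$ as a direct summand after adding a free $\Lambda_F$-module.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:basic}, for $n\gg0$ the module $M_{[n]}$ is indecomposable and the $\theta_i$ are independent on it. Tensor a projective resolution of $M$ with the Koszul complex on $x_1^n,\dots,x_d^n$. This resolves $M_{[n]}$; let $X$ be the resulting $d$-th syzygy. The Koszul differential vanishes after truncation. Therefore $X_{[n]}$ is a direct sum indexed by the Koszul degree, and the summand of degree $d$ is $M_{[n]}$. By the Krull--Schmidt theorem, some indecomposable summand $Y$ of $X$ satisfies (1). If $\kappa_Y(\theta)=0$, then the class of $\theta$ vanishes on $Y_{[n]}$ and on its summand $M_{[n]}$. This proves (2), and (3) is Schanuel's lemma.
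\end{proof}

In the rest of this section, $\Lambda$ is an order over $k$. The results apply equally to orders over $K$.

\begin{lemma}\label{lem:rosenlicht}
Let $X$ be a lattice over $k[B]$, and let $t_n$ be the rank of the Kodaira--Spencer map of the $n$-th truncation of $X_{k(B)}$. There are a dense open subset $B_n\subseteq B$ and a dominant morphism $B_n\to Q_n$, with $\dim Q_n=t_n$, such that two points have the same image if and only if their fibres have isomorphic $n$-th truncations.
\end{lemma}
\begin{proof}
The truncated structure map is a morphism $f$ from $B$ to an affine space on which the connected group $G=\GL_r(k[\x]/(x_1^n,\dots,x_d^n))$ acts by conjugation. The orbits of structure maps are the isomorphism classes, and their tangent spaces are the spaces of coboundaries. By Rosenlicht's theorem \cite{Ros56} and generic smoothness, the closure of $Gf(B)$ has a $G$-stable dense open subset $U$ with a smooth surjection $U\to Q_n$ whose geometric fibres are the orbits. The set $B_n:=f^{-1}(U)$ dominates $Q_n$. At its generic point, the differential of $B_n\to Q_n$ is surjective and has the same kernel as the Kodaira--Spencer map.
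\end{proof}

\begin{proposition}\label{prop:families}
Let $p\ge0$.
\begin{enumerate}
\item Given a $p$-parameter family over $B$, its fibre $M$ over the algebraic closure $F$ of $k(B)$ is indecomposable, and $\kappa_M$ is injective on $\Der_k(F)$.
\item Let $M$ be an indecomposable lattice over an algebraically closed field $F\supseteq k$ with $t(M)\ge p$. Then $\Lambda$ has a $p$-parameter family of rank at least $\rk M$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Since $k$ is uncountable, every nonzero countably generated commutative $k$-algebra admits a homomorphism to $k$. Apply this to the algebra generated by $k[B]$ and the coefficients of an idempotent endomorphism of $M$. We obtain an idempotent of the same trace on some fibre, so the idempotent is trivial.

Suppose that $\theta\ne0$ and $\theta(\rho)=[\gamma,\rho]$. The operator $\theta-\gamma$ on $F[[\x]]^r$ commutes with $\rho$. For $c\in\mathbb N$, the operator $g_c:=\exp(cu\theta)\exp(-cu(\theta-\gamma))$ is linear over $F[[u]][[\x]]$ and conjugates $\rho$ to $\exp(cu\theta)(\rho)$. Choose $f\in k[B]$ with $\theta f\ne0$. The homomorphisms $\exp(cu\theta)\colon k[B]\to F[[u]]$ take pairwise distinct values at $f$. Their images, the coefficients of all $g_c^{\pm1}$, and the inverses of the differences of these values generate a countably generated subalgebra of $F((u))$. A homomorphism from it to $k$ gives infinitely many points of $B$ with isomorphic fibres, which is a contradiction.

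(2) Take $n$ and $Y$ from Lemma~\ref{lem:syzygy}. We first show that $Y$ is defined over a finitely generated $k$-subalgebra $A\subset F$. This holds for $M_{[n]}$. By taking a syzygy, adding a free module and localising $A$, we get a lattice $X$ over $A$ such that $Y$ is a summand of $X_F$. For every flat noetherian $A$-algebra $A'$, the map $A[[\x]]\to A'[[\x]]$ is flat, and so
\[
\End(X_{A'})/(\x)\cong\bigl(\End(X)/(\x)\bigr)\otimes_AA' .
\]
The field $F$ is a filtered union of finitely generated flat $A$-algebras. After enlarging $A$, the idempotent defining $Y$ therefore comes, modulo $(\x)$, from an idempotent of $\End(X)/(\x)$. Lift the latter to $\End(X)$. After a further localisation, its image is a lattice over $A$. Its fibre over $F$ is isomorphic to $Y$, because idempotents congruent modulo $(\x)$ are conjugate.

Put $B:=\operatorname{Spec}A$. By Lemma~\ref{lem:basic} and \eqref{eq:chain}, for $n'\gg0$ the module $Y_{[n']}$ is indecomposable and $t_{n'}\ge p$. Indecomposability of finite-dimensional modules is a constructible condition, so all fibres are indecomposable after shrinking $B$. Now restrict to a $p$-dimensional affine locally closed subvariety of $B_{n'}$ which is quasi-finite over $Q_{n'}$.
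\end{proof}

\begin{remark}\label{rem:definitions}
Tameness is often defined by requiring that the indecomposable modules be covered by families over curves, finitely or countably many in each rank. This implies tameness in our sense. Indeed, a two-parameter family has $\dim Q_n=2$ for $n\gg0$, by Proposition~\ref{prop:families}(1) and Lemma~\ref{lem:basic}(3). Each family over a curve accounts for a constructible subset of $Q_n$ of dimension at most one, and countably many such subsets cannot cover a dense open set.

Wildness is defined either by the existence of families with arbitrarily many parameters, or by an exact $k$-linear representation embedding of the finite-dimensional $k\langle a,b\rangle$-modules given by a bimodule; see \cite{DGK03}. Either condition gives a two-parameter family. Thus Theorem~\ref{thm:main}(3) implies the tame clause of the conjecture for each of these definitions.
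\end{remark}

\section{Reduction to the special fibre}\label{sec:models}
In this section, $\Lambda$ is an order over $k[[s]]$. Two lattices over extension fields of $k((s))$ are called \emph{conjugate} if they become isomorphic under some $k((s))$-embeddings into a common field. This is an equivalence relation, and it preserves the rank.

Let $Y_0$ be an indecomposable lattice over an algebraically closed extension of $k((s))$, and let $p\ge0$. A \emph{model} of $(Y_0,p)$ is a lattice $\cX$ over a ring $\ell[[s^{1/a}]]$, where $\ell\supseteq k$ is algebraically closed, satisfying the following conditions.
\begin{itemize}
\item[(M1)] $e(\cX)<\infty$.
\item[(M2)] The lattice $\cX_{P(\ell)}$ has an indecomposable summand $Y$ conjugate to $Y_0$, and there are commuting derivations $\partial_1,\dots,\partial_p\in\Der_k(\ell)$ which are independent on $Y$.
\end{itemize}

\subsection{Existence of models}

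\begin{proposition}\label{prop:exist}
Suppose that $\Lambda_K$ has a $p$-parameter family of rank $r$. Then there is a lattice $Y_0$ of rank at least $r$ such that $(Y_0,p)$ has a model.
\end{proposition}
\begin{proof}
Let $B$ be the base of the family, and let $\ell$ be the algebraic closure of a rational function field $k(c_1,\dots,c_p)$. Comparing coefficients of powers of $s$ shows that the $c_i\in P(\ell)$ are algebraically independent over $K$. We may thus identify the algebraic closure of $K(B)$ with that of $K(c_1,\dots,c_p)$ inside $P(\ell)$. By Proposition~\ref{prop:families}(1) and Lemma~\ref{lem:basic}(1), the family gives an indecomposable lattice $M$ over $P(\ell)$ on which the derivations $\partial/\partial c_i$ are independent. Take $n$ and $Y_0:=Y$ from Lemma~\ref{lem:syzygy}.

The module $M_{[n]}$ is defined over the fraction field of $V=\ell[[s^{1/a}]]$ for some $a$. Since $\Lambda_V/(x_1^n,\dots,x_d^n)$ is finite over $V$, this form of $M_{[n]}$ is spanned by a $\Lambda_V$-submodule $N$ which is finite and free over $V$. Let $\cX$ be the direct sum of a $d$-th syzygy of $N$ and a sufficiently large free module. Then (M2) holds by Lemma~\ref{lem:syzygy}. Up to a free summand, $\overline\cX$ is a $d$-th syzygy of a module of finite length. It is therefore projective at every non-maximal prime of $\ell[[\x]]$, which gives (M1).
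\end{proof}

\subsection{Extremal models}
Suppose that $(Y_0,p)$ has a model. Among all its models, over all rings $\ell[[s^{1/a}]]$, we choose $\cX$ by imposing the following conditions in order:
\begin{equation}\label{eq:extremal}
\rk\cX\text{ is minimal},\qquad e(\cX)\text{ is minimal},\qquad m(\overline\cX)\text{ is maximal}.
\end{equation}
We keep the notation $Y$, $\partial_i$ of (M2). Put $\pi:=s^{1/a}$ and $V:=\ell[[\pi]]$, and let $\rho$ be the structure map of $\cX$. Put $E:=\Ext^1(\cX,\cX)$ and $j:=\dim_\ell E[\pi]$.

\begin{lemma}\label{lem:defect}
We have $j\ge m(\overline\cX)-1$.
\end{lemma}
\begin{proof}
In any direct sum decomposition of $\cX$, one summand is again a model. Hence $\cX$ is indecomposable and $\End(\cX)$ is local. By Lemma~\ref{lem:central}(1), its central quotient is a local subalgebra of codimension $j$ in $\End(\overline\cX)$. A complete set of primitive orthogonal idempotents of $\End(\overline\cX)$ spans a subalgebra $\ell^m$, where $m=m(\overline\cX)$. The intersection of these two subalgebras has no nontrivial idempotent, so it equals $\ell$. Therefore $j\ge m-1$.
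\end{proof}

Let $H$ and $\rho_H$ be given by Proposition~\ref{prop:hull} for $\overline\cX$. After a change of basis of $\cX$, there is a $V$-algebra map $\alpha\colon H\to V$ with $\alpha(\rho_H)=\rho$. Put $S:=V[[u_1,\dots,u_{p+j}]]$, and consider the Taylor homomorphism
\[
\tau:=\exp(u_1\partial_1+\dots+u_p\partial_p)\colon P(\ell)\longrightarrow P(\ell)[[u_1,\dots,u_{p+j}]].
\]
It fixes $k((s))$ and maps $V$ into $S$. We always regard $S$ as a $V$-algebra by the usual inclusion. Then $\tau(\rho)$ is a lift of $\overline\cX$ over $S$.

\begin{proposition}\label{prop:dimension}
There is a local $V$-algebra map $\psi\colon H\to S$ such that $\psi(\rho_H)$ is equivalent to $\tau(\rho)$ and the domain $D:=H/\ker\psi$ has dimension at least $p+j+1$.
\end{proposition}
\begin{proof}
Let $\Theta$ be the module of $V$-derivations $H\to V$ along $\alpha$. A derivation is determined by its values on the $z_h$, so $\Theta$ is finite and free over $V$. Proposition~\ref{prop:hull}(2), applied to $V[\varepsilon]/(\varepsilon^2)\to V$, shows that
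\[
\Theta\longrightarrow E,\qquad\eta\longmapsto[\eta(\rho_H)],
\]
is surjective. Let $\Theta_0$ be its kernel. By the snake lemma, $E[\pi]$ embeds in $\Theta_0/\pi\Theta_0$. Hence $\Theta_0$ has rank at least $j$.

Choose $\eta_1,\dots,\eta_p\in\Theta$ mapping to the classes $[\partial_i(\rho)]$, and choose linearly independent $\eta_{p+1},\dots,\eta_{p+j}\in\Theta_0$. The classes $[\partial_i(\rho)]$ are linearly independent over $V$ by (M2). Thus $\eta_1,\dots,\eta_{p+j}$ are linearly independent. The homomorphism
\[
\alpha+\sum_{i=1}^{p+j}u_i\eta_i\colon H\longrightarrow S/(u)^2
\]
sends $\rho_H$ to a lift equivalent to $\rho+\sum_{i\le p}u_i\partial_i(\rho)$, which is the reduction of $\tau(\rho)$. By Proposition~\ref{prop:hull}(2), it lifts to a map $\psi\colon H\to S$ with $\psi(\rho_H)$ equivalent to $\tau(\rho)$.

Let $\fP$ be the image of $\ker\alpha$ in $D$, and put $L:=\Frac V$. The map $\psi$ induces a local homomorphism $D_\fP\to L[[u]]$ which is the identity on the residue field $L$. It is surjective on cotangent spaces because the $\eta_i$ are linearly independent. Hence the completion of $D_\fP$ maps onto $L[[u]]$, and $\fP$ has height at least $p+j$. Since $D/\fP=V$, the claim follows.
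\end{proof}

\subsection{The new model}
The ring $D$ is a complete local domain containing $V$, with residue field $\ell$. Extend $\pi$ to a system of parameters $\pi,w_1,\dots,w_q$ of $D$. Then $D$ is finite over $V[[w]]=\ell[[w]][[\pi]]$, and
\begin{equation}\label{eq:q}
q\ge p+j .
\end{equation}
Let $\ell'$ be an algebraic closure of $\Frac\ell[[w]]$. The inclusion $V[[w]]\subset\ell'[[\pi]]$ extends to an embedding of $D$ in $P(\ell')$. By finiteness, its image lies in $V':=\ell'[[\pi^{1/b}]]$ for some $b$. Let $\cX'$ be the lattice over $V'$ obtained from $\rho_H$ through $H\to D\subset V'$.

The operators $\partial/\partial w_i$ extend to commuting derivations $\delta_1,\dots,\delta_q$ of $\ell'$ over $\ell$. They act coefficientwise on $P(\ell')$ and restrict to the usual partial derivatives on $V[[w]]$. Hence they preserve the algebraic closure $F$ of $\Frac D$ in $P(\ell')$.

\begin{lemma}\label{lem:generic}
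The lattice $\cX'$ satisfies \textup{(M2)}.
\end{lemma}
\begin{proof}
Let $\Omega$ be an algebraic closure of $\Frac P(\ell)[[u]]$, and extend $\psi$ to an embedding $F\to\Omega$. Let $X$ be the lattice over $F$ defined by $\rho_H$, so that $X_{P(\ell')}=\cX'_{P(\ell')}$. By Proposition~\ref{prop:dimension}, $\psi^*X\cong\tau^*\cX_{P(\ell)}$. By Lemma~\ref{lem:basic}(1) and the Krull--Schmidt theorem, $X$ has an indecomposable summand $Y'$ with $\psi^*Y'\cong\tau^*Y$. In particular, $Y'$ is conjugate to $Y_0$.

The derivations $\partial/\partial u_i$ extend to $\Omega$. For $i\le p$ we have
\[
\frac{\partial}{\partial u_i}\circ\tau=\tau\circ\partial_i,
\qquad
\frac{\partial}{\partial u_i}\circ\psi=\sum_{h=1}^q\frac{\partial\psi(w_h)}{\partial u_i}\,\psi\circ\delta_h .
\]
The first identity holds because the $\partial_i$ commute. The second holds on $V[[w]]$ by the chain rule, and hence on the algebraic extension $F$ of its fraction field. By \eqref{eq:chain} and the first identity, $\partial/\partial u_1,\dots,\partial/\partial u_p$ are independent on $\tau^*Y$. By the second, their classes lie in the span of the classes $\psi^*\kappa_{Y'}(\delta_h)$. Therefore some $p$ of the $\delta_h$ are independent on $Y'$, and so on $Y'_{P(\ell')}$.
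\end{proof}

\begin{lemma}\label{lem:special}
The lattice $\cX'$ is a model with $e(\cX')=e(\cX)$, and $\delta_1,\dots,\delta_q$ are independent on $\overline{\cX'}$.
\end{lemma}
\begin{proof}
Let $D_0$ be the image of $D$ in the residue field $\ell'$ of $V'$. It is a quotient of $H/\pi H$, and it is a local domain finite over $\ell[[w]]$. Put $F_0:=\Frac D_0$, and let $\rho_1$ be the image of $\rho_H$ over $D_0$. Then $\overline{\cX'}$ is obtained by field extension from the lattice $X_1$ over $F_0$ defined by $\rho_1$.

Choose a complete discrete valuation ring $O$ which contains and dominates $D_0$, and let $\mathcal Z$ be the lattice over $O$ defined by $\rho_1$. Its reduction is a field extension of $\overline\cX$, and its generic fibre is a field extension of $X_1$. Lemma~\ref{lem:central}(2) gives $e(\cX')\le e(\mathcal Z)=e(\cX)$. Together with Lemma~\ref{lem:generic}, this shows that $\cX'$ is a model. It has the same rank as $\cX$, so \eqref{eq:extremal} forces $e(\cX')=e(\cX)$. By Lemma~\ref{lem:central}(2) again,
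\begin{equation}\label{eq:injective}
\Ext^1(\mathcal Z,\mathcal Z)\longrightarrow\Ext^1(\mathcal Z_{\Frac O},\mathcal Z_{\Frac O})\quad\text{is injective}.
\end{equation}

Let $\theta$ be a nonzero $F_0$-linear combination of the $\delta_i$. By Lemma~\ref{lem:basic}(1), it suffices to prove $\kappa_{X_1}(\theta)\ne0$. Since $D_0$ is finite over $\ell[[w]]$, the set $\theta(D_0)$ lies in a finitely generated $D_0$-module. Hence $\theta$ satisfies the chain rule with respect to the presentation $\ell[[z_1,\dots,z_e]]\to D_0$. In particular, some $\theta(z_h)$ is nonzero. After dividing $\theta$ by a value $\theta(z_h)$ of least valuation, we may assume that all $\theta(z_h)$ lie in $O$ and that one of them equals $1$.

Lift the entries of $\rho_H$ modulo $\pi$ to matrices $\widetilde\rho$ over $\ell[[z]][[\x]]$. Then
\[
\theta(\rho_1)=\sum_h\theta(z_h)\,\frac{\partial\widetilde\rho}{\partial z_h}
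\]
has coefficients in $O$, so it is a cocycle for $\mathcal Z$. The $z_h$ lie in the maximal ideal of $O$. Thus the reduction of this cocycle is $\sum_h\overline{\theta(z_h)}\,\xi_h$, whose class is nonzero by Proposition~\ref{prop:hull}(1). It follows that $\theta(\rho_1)$ is nonzero in $\Ext^1(\mathcal Z,\mathcal Z)$, and \eqref{eq:injective} gives $\kappa_{X_1}(\theta)\ne0$.
\end{proof}

\subsection{Summary}
We can now give the precise form of \eqref{eq:intro}.

\begin{theorem}\label{thm:inequality}
If $(Y_0,p)$ has a model, then it has a model whose reduction is a direct sum $N_1\oplus\dots\oplus N_m$ of indecomposable lattices with
\[
\sum_{i=1}^m\bigl(t(N_i)-1\bigr)\ge p-1 .
\]
\end{theorem}
\begin{proof}
Take the model $\cX'$. By Lemma~\ref{lem:special} and the last condition in \eqref{eq:extremal}, we have $m:=m(\overline{\cX'})\le m(\overline\cX)$. Combining \eqref{eq:subadd}, Lemma~\ref{lem:special}, \eqref{eq:q} and Lemma~\ref{lem:defect}, we obtain
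\[
\sum_it(N_i)\ge t(\overline{\cX'})\ge q\ge p+j\ge p+m(\overline\cX)-1\ge p+m-1 .\qedhere
\]
\end{proof}

\section{Representation type of the generic fibre}\label{sec:types}
We now carry out Step~3, beginning with the statement for orders.

\begin{theorem}\label{thm:orders}
Let $\Lambda$ be an order over $k[[s]]$.
\begin{enumerate}
\item If $\Lambda_k$ has no two-parameter family, then neither has $\Lambda_K$.
\item If $\Lambda_k$ has no one-parameter family, then neither has $\Lambda_K$. In this case, for every indecomposable $\Lambda_K$-lattice there is an indecomposable $\Lambda_k$-lattice of at least the same rank.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $\Lambda_K$ has a $p$-parameter family of rank $r$. Proposition~\ref{prop:exist} and Theorem~\ref{thm:inequality} give indecomposable lattices $N_1,\dots,N_m$ for $\Lambda_k$, over an algebraically closed extension of $k$, of total rank at least $r$.

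In case (1), Proposition~\ref{prop:families}(2) gives $t(N_i)\le1$ for all $i$. The inequality then yields $p\le1$. In case (2), it gives $t(N_i)=0$, so that $-m\ge p-1$. Hence $p=0$ and $m=1$. Thus $\rk N_1\ge r$, and Proposition~\ref{prop:families}(2) with $p=0$ provides an indecomposable lattice over $k$ of rank at least $r$.
\end{proof}

\subsection{Tame type}
\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(3)}]
Choose $\Lambda$ as in Lemma~\ref{lem:order}. A two-parameter family for the direct factor $R'$ is also one for $\Lambda_K$, and this is excluded by Theorem~\ref{thm:orders}(1).
\end{proof}

\subsection{Finite type}
We use two classical results. A finite singularity is isolated by \cite{Aus86a}. Conversely, an isolated singularity is finite as soon as the multiplicities of its indecomposable MCM modules are bounded. This is the first Brauer--Thrall theorem of \cite{Die87,Yos87}; see also \cite[Chapter~15]{LW12}.

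\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)}]
Since $R$ is isolated, so is $R'$ by Lemma~\ref{lem:order}. By Theorem~\ref{thm:orders}(2), the ranks of the indecomposable MCM $R'$-modules $M$ are bounded. The multiplicity of $M$ is at most $\dim_KM/\x M=\rk M$. Hence $R'$ is finite.
\end{proof}

For surfaces, the argument gives a numerical refinement of the theorem of \cite{EV85}. When $G$ is cyclic, it recovers the result of \cite[Section~7]{KSB88} that cyclic quotient singularities deform to cyclic quotient singularities.

\begin{corollary}\label{cor:quotient}
Let $G\subset\GL_2(k)$ be a finite group without pseudo-reflections, and suppose that $R=k[[y_1,y_2]]^G$ deforms to $R'$. Then $R'\cong K[[y_1,y_2]]^{G'}$ for a finite group $G'$ without pseudo-reflections. The largest degree of an irreducible representation of $G'$ is at most that of $G$.
\end{corollary}
\begin{proof}
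By \cite{Aus86b,Esn85}, the finite surface singularities are exactly the rings of this form, and the generic ranks of their indecomposable MCM modules are the degrees of the irreducible representations. This gives the first assertion.

Let $M$ be an indecomposable MCM $R'$-module, and apply Proposition~\ref{prop:exist} with $p=0$. By Lemma~\ref{lem:syzygy}(1), $Y_0$ is an $R'$-module whose generic rank is at least that of $M$. As in the proof of Theorem~\ref{thm:orders}(2), there is a model $\cX$, over some $V=\ell[[\pi]]$, with $\overline\cX$ indecomposable. The generic rank $c$ of $\overline\cX$ is the degree of an irreducible representation of $G$. The ring $\Lambda_V$ is a domain because $\Lambda_V/\pi\Lambda_V$ is one, and comparing ranks over $V[[\x]]$ shows that $\cX$ has generic rank $c$. By flatness, $\cX_{P(\ell)}$ has generic rank $c$ on each factor of $\Lambda_{P(\ell)}$. It has a summand conjugate to $Y_0$, so the generic rank of $M$ is at most $c$.
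\end{proof}

\subsection{Discrete type}
For a non-isolated singularity, the absence of one-parameter families does not immediately give countability, since the modules of a fixed rank need not lie in countably many families. We therefore count them separately. The next two statements are written over $k$ and will be applied over $K$.

\begin{lemma}\label{lem:constant}
Suppose that a singularity $R$ has no one-parameter family. In any family over a variety $B$, the fibres outside a countable union of proper closed subsets are mutually isomorphic. Moreover, the family contains only countably many isomorphism classes.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:families}(2) and \eqref{eq:subadd}, the Kodaira--Spencer map of the generic fibre is zero. Hence each $Q_n$ in Lemma~\ref{lem:rosenlicht} is a point, and the fibres over $\bigcap_nB_n$ are isomorphic by Lemma~\ref{lem:basic}(2). The second claim follows by induction on $\dim B$.
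\end{proof}

We also use the following consequence of \cite[Proposition~2.2]{Tak10}. Over a Cohen--Macaulay local ring of dimension $c$, an MCM module which is locally free on the punctured spectrum is a direct summand of a $c$-th syzygy of a module of finite length, up to free summands.

\begin{proposition}\label{prop:countable}
If a singularity $R$ has no one-parameter family and $\dim\Sing R\le1$, then $R$ is discrete.
\end{proposition}
\begin{proof}
(a) \emph{Only countably many MCM modules are locally free on the punctured spectrum.} The modules of finite length are parametrised by countably many varieties, and their $d$-th syzygies form families. The claim follows from Lemma~\ref{lem:constant}, the result just quoted and the Krull--Schmidt theorem.

(b) \emph{If $\fp$ is a non-maximal singular prime, then $R_\fp$ has only countably many MCM modules.} The ring $R_\fp$ is an isolated singularity of dimension $d-1$. A finitely generated $R_\fp$-module is determined by its completion, so it has only finitely many direct summands up to isomorphism. It thus suffices to count, up to free summands, the $(d-1)$-th syzygies of $R_\fp$-modules of finite length.

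Choose a non-unit $u\in R\setminus\fp$ and put $F:=k((u))\subset R_\fp$. For each $n$, the ring $R/\fp^n$ is finite over $k[[u]]$,\linebreak[1] and $R_\fp/\fp^nR_\fp=(R/\fp^n)[1/u]$. Its modules of a given dimension are the $F$-points of an affine $F$-scheme. We take as coordinates the matrix entries of finitely many $k[[u]]$-module generators of $R/\fp^n$. Let $Z$ be a closed subvariety of this scheme. We prove by induction on $c:=\dim Z$ that $Z(F)$ yields countably many syzygies. We may assume that $Z(F)$ contains a smooth point $z$. After conjugating $Z$ by a fixed matrix, the coordinates of $z$ lie in $k[[u]]$.

Some $c$ of the coordinates, with values $z_1,\dots,z_c$ at $z$, are \'etale coordinates there. By the implicit function theorem, for $a\gg0$ there is a point of $Z$ with all coordinates in $k[b_1,\dots,b_c][[u]]$ and with \'etale coordinates $z_i+u^ab_i$. It defines a flat family over $\mathbb A^c_k$ of $R$-modules of depth one. Its $(d-1)$-th syzygy is a family of MCM $R$-modules. Apply Lemma~\ref{lem:constant} and localise at $\fp$. The very general points $b\in k^c$ give a subset $\Sigma\subseteq Z(F)$ on which the syzygy is constant up to free summands. The \'etale coordinates of $\Sigma$ are Zariski dense in $\mathbb A^c_F$, so $\Sigma$ is Zariski dense in $Z$.

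The completion of $R_\fp$ is an order over $F$ in $d-1$ variables. After shrinking $Z$, a $(d-1)$-th syzygy of the universal module is a lattice over $F[Z]$. Its fibres over $\Sigma$ have equal rank and agree up to free summands, so they are all isomorphic to one lattice $N$. For each $n'$, the locus where the $n'$-th truncation is geometrically isomorphic to $N_{[n']}$ is constructible and dense. It therefore contains a dense open subset $Z_{n'}$. By the Noether--Deuring theorem and Lemma~\ref{lem:basic}(2), every $F$-point of $\bigcap_{n'}Z_{n'}$ has fibre $N$. The remaining points lie in countably many proper closed subvarieties, and the induction is complete.

(c) \emph{Conclusion.} There are finitely many non-maximal singular primes $\fp_1,\dots,\fp_l$. By (b), it suffices to fix an MCM module $M$ and count the MCM modules $M'$ with $M'_{\fp_i}\cong M_{\fp_i}$ for all $i$. Choose maps $f_i\colon M\to M'$ which are invertible at $\fp_i$, and elements $a_i\in\bigcap_{h\ne i}\fp_h\setminus\fp_i$. Then $\sum_ia_if_i$ is invertible at every $\fp_i$. Adding a surjection $R^n\to M'$, we obtain an exact sequence
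\[
0\longrightarrow U\xrightarrow{\ g\ }W\longrightarrow M'\longrightarrow0,\qquad W:=M\oplus R^n .
\]
It splits at every non-maximal prime, and $U$ is MCM and locally free on the punctured spectrum. By (a), there are countably many possibilities for $(U,W)$.

The local splitting shows that $\End(W)g$ has finite colength in $\Hom(U,W)$. Hence every map sufficiently close to $g$ has the form $(1+\beta)g$ with $\beta\in(\x)\End(W)$, and its cokernel is isomorphic to $M'$. We may therefore take $g$ in a fixed dense subspace of $\Hom(U,W)$ of countable dimension. In each finite-dimensional subspace, the maps which are injective modulo $(\x)$ form an open subset, and their cokernels form families over its affine open subsets. Lemma~\ref{lem:constant} now gives countably many possibilities for $M'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)}]
Since $k$ is uncountable, a discrete singularity $R$ has no one-parameter family. Neither has $R'$, by Theorem~\ref{thm:orders}(2). It is proved in \cite{HL03} that the singular locus of a discrete singularity has dimension at most one. Hence $\dim\Sing R'\le1$ by Lemma~\ref{lem:order}, and Proposition~\ref{prop:countable} applies to $R'$.
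\end{proof}

\subsection{Algebraic families}
We finish with the translation to closed fibres.

\begin{corollary}\label{cor:verygeneral}
Let $\mathfrak X\to B$ be a flat morphism of finite type to a complex variety, with a section $\sigma$. Let $R_b$ be the completed local ring of the fibre $\mathfrak X_b$ at $\sigma(b)$. If $R_{b_0}$ is Cohen--Macaulay and finite \textup(resp.\ discrete, tame\textup) for one point $b_0$, then so is $R_b$ for all $b$ outside a countable union of proper closed subsets.
\end{corollary}
\begin{proof}
The data are defined over a countable algebraically closed subfield $k_0\subset\mathbb C$. Let $b\ne b_0$ lie on no proper closed subset defined over $k_0$. Choose an irreducible curve through $b_0$ and $b$, and a formal branch $\gamma\colon\operatorname{Spec}\mathbb C[[s]]\to B$ of it at $b_0$. Pulling back along $\gamma$ shows that $R_{b_0}$ deforms to the completed local ring $R'$, along the section, of the fibre over the $K$-point $\gamma$.

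Both $\gamma$ and $b$ embed $k_0(B)$ in an algebraically closed field of the cardinality of the continuum. Hence there is an isomorphism $K\cong\mathbb C$ over $k_0$ carrying $\gamma$ to $b$. It identifies $R'$ with $R_b$ and preserves the three types. The claim follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
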